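\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IK}{{\mathbb K}}
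\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}
\title[The cotangent sheaf and Frobenius systems]
{Strong resolution of the cotangent sheaf and monomialization of Frobenius systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 14E15, 32S45; Secondary 32S20, 32S65, 58A17}
\keywords{Resolution of singularities, Hsiang-Pati coordinates, Pfaffian system, logarithmic Fitting ideals}

\begin{abstract}
We consider the problem of making a sheaf of $1$-forms monomial by global blowings-up with smooth centres, in characteristic zero. Belotto da Silva, Bierstone, Grandjean and Milman solved it for the cotangent sheaf of a variety of dimension at most three. Working in any dimension, we strengthen their conclusion and weaken their hypothesis. First, every algebraic variety has a resolution on which the pulled-back cotangent sheaf is locally generated by forms $d(u^{\alpha_i})$ and $u^{\beta_j}dv_j$, where each $\beta_j$ depends linearly on the $\alpha_i\le\beta_j$. This is the strong form of the Hsiang-Pati conjecture. Up to quasi-isometry, it makes the Fubini-Study metric locally a warped product along every stratum of the exceptional divisor. Secondly, we principalize, functorially, all Fitting ideals of any algebraic or analytic module of logarithmic $1$-forms that generates a differential ideal; no first integrals are needed. Without the latter hypothesis the statement is false, even for modules of full rank.
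\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
This article concerns normal forms for sheaves of differential forms under blowing up. Let $X_0$ be a reduced variety of pure dimension $n$, either algebraic over a field $\IK$ of characteristic zero, or real- or complex-analytic. By a \emph{resolution} $\s:(X,E)\to X_0$ we mean a proper modification with $X$ smooth, which is an isomorphism over the smooth locus, and for which $E=\s^{-1}(\Sing X_0)$ is a simple normal crossings divisor. Write $\s^*\Om^1_{X_0}$ for the submodule of $\Om^1_X$ generated by the pulled-back forms.

\begin{conjecture}[\emph{Hsiang-Pati conjecture, strong form}]\label{conj}
For a suitable resolution $\s$, every point of $X$ is the origin of (\'etale or analytic) coordinates $(u_1,\ldots,u_s,v_1,\ldots,v_{n-s})$ in which $\s^*\Om^1_{X_0}$ has generators
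\begin{equation}\label{eq:HP}
d(u^{\alpha_1}),\ldots,d(u^{\alpha_s}),\qquad d(u^{\beta_1}v_1),\ldots,d(u^{\beta_{n-s}}v_{n-s}),
\end{equation}
such that
\begin{enumerate}
\item $E=(u_1\cdots u_s=0)$;
\item the $\alpha_i$ form a basis of $\IQ^s$;
\item any two of the exponents $\alpha_i,\beta_j$ are comparable componentwise;
\item each $\beta_j$ is a $\IQ$-linear combination of those $\alpha_i$ with $\alpha_i\le\beta_j$.
\end{enumerate}
\end{conjecture}

Coordinates satisfying (1)--(3) are called \emph{Hsiang-Pati coordinates}. Their existence is \cite[Conjecture 1.1]{BBGM}, where the formulation is attributed to Youssin \cite{Y}. Condition (4) is proposed in \cite[Remarks 3.2(2)]{BBGM}, again with a reference to Youssin, and it is noted there that (4) can be reached locally. Our first main result achieves it globally.

\begin{theorem}\label{thm:strong}
Conjecture \ref{conj}, including condition (4), holds for algebraic varieties of every dimension. A resolution as required can be obtained from any given one by finitely many admissible blowings-up with centres over $\Sing X_0$.
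\end{theorem}

Here \emph{admissible} refers to smooth centres having normal crossings with the exceptional divisor. Condition (4) puts $d(u^{\beta_j})$ in the module generated by the $d(u^{\alpha_i})$, so we can replace $d(u^{\beta_j}v_j)$ in \eqref{eq:HP} by $u^{\beta_j}dv_j$. If $X_0$ is complex projective, the Fubini-Study metric therefore becomes locally quasi-isometric to the warped product
$$
\sum_{i=1}^s|d(u^{\alpha_i})|^2+\sum_{j=1}^{n-s}|u^{\beta_j}|^2\,|dv_j|^2 .
$$
Unlike the model given by (1)--(3), this one is invariant under translation along the stratum $(u=0)$. Passing from (1)--(3) to (4) is a global problem: one may be forced to blow up points where (4) already holds (Example \ref{ex:nonlocal}).

Our second main result, which is used to prove the first, concerns forms that need not come from a morphism. Let $X$ be smooth, algebraic or analytic, with a simple normal crossings divisor $E$. We call a coherent submodule $\cM\subset\Om^1_X(\log E)$ a \emph{Frobenius system} if
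\begin{equation}\label{eq:frob}
d\cM\subset\Om^1_X(\log E)\wedge\cM .
\end{equation}
No condition is imposed on the singularities of $\cM$. Every module generated by closed forms satisfies \eqref{eq:frob}.

\begin{theorem}\label{thm:frob}
Let $\cM$ be a Frobenius system of generic rank $r$ on $(X,E)$. There is a composite of admissible blowings-up $\pi:(X',E')\to(X,E)$ such that the pull-back of $\cM$ is locally generated by
\begin{equation}\label{eq:smith}
u^{\gamma_1}\om_1,\ \ldots,\ u^{\gamma_r}\om_r,\qquad \gamma_1\le\cdots\le\gamma_r,
\end{equation}
where $u$ lists equations of the components of $E'$, and the $\om_i$ are part of a basis of $\Om^1_{X'}(\log E')$. The centres lie over the set where $\cM$ does not already have this form. The construction commutes with \'etale morphisms (local isomorphisms), and every local logarithmic vector field preserving $\cM$ lifts to $(X',E')$.
\end{theorem}

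In particular, all nonzero logarithmic Fitting ideals of any morphism can be principalized by blowing up the source. By \cite[Theorem 1.2]{BBGM}, conditions (1)--(3) can then be achieved for analytic varieties as well. We do not prove (4) in the analytic category; our argument uses affine coverings and Zariski closures.

Hsiang-Pati coordinates were constructed for isolated surface singularities by Hsiang and Pati \cite{HP} and by Pardon and Stern \cite{PS}, and in dimension $\le3$ by Belotto da Silva, Bierstone, Grandjean and Milman \cite[Theorem 1.3]{BBGM}. In higher dimension, Jiang \cite{J} has recently principalized the ideals of minors of orders one and two of a morphism by local blowings-up. Abramovich, Belotto da Silva, Temkin and W{\l}odarczyk \cite{ABTW} resolve foliations that are pull-backs of logarithmically smooth foliations, using weighted blowings-up and orbifolds. Their theorem concerns the saturation of $\cM$, rather than the exponents in \eqref{eq:smith}.

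\subsection{Outline of the paper}
Fitting ideals of $\cM$ do not commute with blowing up. Our way around this difficulty is to use only blowings-up to which certain vector fields lift; contraction with the lifted fields then controls the new Fitting ideals (Section \ref{sec:fit}). Theorem \ref{thm:frob} is proved in Section \ref{sec:proof} by induction on the \emph{class} of $\cM$, the number of directions in which $\cM$ has no infinitesimal symmetry (Section \ref{sec:inv}). The main step monomializes an auxiliary system $\cM+\ka\,\Om^1_X(\log E)$ of smaller class.

Theorem \ref{thm:strong} is proved in Section \ref{sec:strong}. We treat the monomials in \eqref{eq:smith} from the last to the first. The $k$th is replaced by one that behaves like the distance to a $(k-1)$-dimensional variety, and the later ones are left unchanged. Section \ref{sec:limits} shows that \eqref{eq:frob} cannot be dropped, and that Theorem \ref{thm:frob} does not extend to two systems at once.

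Several ingredients are borrowed. The class is modelled on \'E.~Cartan's theory of Cauchy characteristics \cite[Ch.\,II]{EDS}. Differential closure, and the order of an ideal along a module of vector fields, are used as in \cite{Be,BB,ATW}. The ideal \eqref{eq:K} is a variant of W{\l}odarczyk's homogenized ideal \cite{W}. Section \ref{sec:strong} is suggested by the distance functions in Mostowski's Lipschitz stratifications \cite{M}, and uses equations of generic projections as in \cite{K2}.

\subsection{Examples}
Both examples are over $\IC$.

\begin{example}\label{ex:nonlocal}
On $\IC^3$ with $E=(u_1u_2=0)$, let $\cM$ be generated by the differentials of
$$
F_1=u_1u_2,\qquad F_2=u_1^2u_2^3v,\qquad F_3=u_1^4u_2^5 .
$$
These are Hsiang-Pati coordinates. Away from the origin, Hsiang-Pati coordinates satisfy (4), by Lemma \ref{lem:criterion}. Nevertheless, no admissible blowings-up with centres over the origin achieve (4) everywhere.

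Suppose otherwise. Let $S$ and $C$ be the strict transforms of $(u_1=0)$ and $(u_1=v=0)$, and let $b\in C$ lie over the origin. Put $\phi=u_2v=F_2/F_1^2$. At a general point of $S$, the restriction to $S$ of $u_1^{-2}\cM\cap\Om^1(\log E)$ is spanned by $dF_1/F_1$ and $d\phi$, and its residue-free part is spanned by $d\phi$. So a flow preserving $\cM$ and the divisor permutes the level curves of $\phi|_S$. Since $\phi$ vanishes wherever $S$ meets another component of the divisor, such a flow near $b$ preserves $C$. But in coordinates at $b$ satisfying (1)--(4), all the fields $u_i\p_{u_i}$, $\p_{v_j}$ preserve $\cM$, and they are not all tangent to $C$.
\end{example}

\begin{example}
Let $\om=d(xy)+xy^2dx$ near $0\in\IC^2$, with $E=\emptyset$. Then $\Om^1\wedge\om=(x,y)\Om^2$ contains $d\om$, so $\cO\om$ is a Frobenius system. Its kernel is spanned by a field that sends $x^iy^j$ to $(i-j)x^iy^j-jx^{i+1}y^{j+1}$. Hence there is no nonconstant formal first integral, and $\cO\om$ contains no nonzero closed form.
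\end{example}

\subsection{Foliations, period mappings and families}
The following consequences of Theorem \ref{thm:frob} are proved in \S\ref{subsec:cor}. A foliation is \emph{logarithmically smooth} if it is the kernel of a subbundle of $\Om^1_X(\log E)$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item A singular foliation can be made logarithmically smooth by admissible blowings-up if and only if, after some admissible blowings-up, it is generically the kernel of a Frobenius system.
\item Let $V$ be a vector bundle with a flat logarithmic connection, and let $F^p\subset V$ be finitely many subbundles. After admissible blowings-up, the nonzero ideals of minors of the second fundamental form
$T_X(-\log E)\to\bigoplus_p\operatorname{Hom}(F^p,V/F^p)$ are principal monomial ideals.
\item Let $\cM_1,\cM_2$ be Frobenius systems. After admissible blowings-up, $\cM_1$ has the form \eqref{eq:smith}, and so does the image of $\cM_2$ in the quotient of $\Om^1_X(\log E)$ by the saturation of $\cM_1$.
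\end{enumerate}
\end{corollary}

Part (2) applies to the logarithmic differential of a period mapping with unipotent local monodromy. Part (3) applies to a family $f:X_0\to B$, with $\cM_1=(f\circ\s)^*\Om^1_B$ and $\cM_2=\s^*\Om^1_{X_0}$, and monomializes the relative cotangent sheaf.

\section{Logarithmic Fitting ideals of a module of forms}\label{sec:fit}

\subsection{Blowing up and principalization}
Let $X$ be smooth of pure dimension $n$, with a simple normal crossings divisor $E$. A \emph{monomial} is an ideal sheaf locally generated by one product of equations of components of $E$. We use the same letter for a monomial and a local generator. If a product of ideals is a monomial, then so is each factor. We often use the fact that, in a local ring, a finite sum of ideals which is principal equals one of its summands.

An admissible blowing-up has a smooth nowhere dense centre $C$ with normal crossings with $E$. The new divisor is the inverse image of $E\cup C$; if $C$ is a hypersurface, the only effect is to add it to $E$. Ideals are pulled back without change of notation. In the analytic category we work near a compact set. The constructions of Sections \ref{sec:fit}--\ref{sec:proof} commute with restriction, up to empty blowings-up. They therefore glue to a proper morphism that is a finite sequence of blowings-up over each relatively compact open set, as in \cite[\S2.1]{BBGM}.

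Write $\Om=\Om^1_X(\log E)$, and let $\cD$ be its dual, the sheaf of logarithmic vector fields. If $m$ is a monomial, then $d(m\cO)\subset m\Om$, so $\cD$ preserves $m$. For an admissible sequence $\pi:X'\to X$ we have $\pi^*\Om\subset\Om'$ and $\cD'\subset\pi^*\cD$. A local section of $\cD$ \emph{lifts} if it belongs to $\cD'$ over its domain.

\begin{theorem}[Principalization]\label{thm:princ}
To every coherent ideal $\cK$ with nonzero stalks, one can associate an admissible sequence that makes $\cK$ a monomial, such that:
\begin{enumerate}
\item the centres lie over the set where $\cK$ is not a monomial;
\item the sequence commutes with smooth morphisms, up to empty blowings-up;
\item every local section $\xi$ of $\cD$ with $\xi(\cK)\subset\cK$ lifts.
\end{enumerate}
\end{theorem}

We call this sequence \emph{the principalization} of $\cK$. It is functorial principalization \cite{BM1,BM2,K,W,W2}, applied to the quotient of $\cK$ by its largest monomial factor. Property (3) is a known consequence of (2); cf.\ \cite{Be}. Indeed, in the analytic case, the flow of $\xi$ and the projection $(x,t)\mapsto x$ are smooth morphisms with the same pull-back of $(E,\cK)$, so the flow preserves the successive centres. The algebraic case follows by the Lefschetz principle, because the algorithm commutes with field extension and with analytification.

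\subsection{Ideals of minors}
Let $\cM\subset\Om$ be coherent. We write $\cM(\xi)$ for the ideal of values of $\cM$ on a vector field $\xi$, and $\cM'\subset\Om'$ for the module generated by the pull-back of $\cM$ to $X'$. Let $I_j(\cM)$ be the ideal generated by the coefficients, in a basis of $\bigwedge^j\Om$, of all products of $j$ sections of $\cM$. Thus $I_j(\cM)$ is the $(n-j)$th Fitting ideal of $\Om/\cM$, and $I_0=\cO$.

We say that $\cM$ is \emph{$k$-monomial} if $I_1(\cM),\ldots,I_k(\cM)$ are monomials. We say that $\cM$ is \emph{monomial} if this holds with $k$ the generic rank.

\begin{lemma}\label{lem:smith}
$\cM$ is $k$-monomial if and only if there are monomials $1=m_0\mid m_1\mid\cdots\mid m_k$ and, locally, a basis $\om_1,\ldots,\om_n$ of $\Om$, with dual basis $\xi_1,\ldots,\xi_n$, such that
\begin{equation}\label{eq:split}
\cM=\bigoplus_{i\le k}\cO\,m_i\om_i\ \oplus\ \cN,\qquad \cN\subset\bigoplus_{i>k}\cO\,m_k\om_i .
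\end{equation}
In this case, $I_j(\cM)=m_1\cdots m_j$ for $j\le k$, and $I_{k+1}(\cM)=I_k(\cM)\,I_1(\cN)$.
\end{lemma}

\begin{proof}
The formulas follow directly from \eqref{eq:split}. We obtain \eqref{eq:split} by induction on $k$. If it holds for $k$ and $I_{k+1}(\cM)$ is a monomial, then $I_1(\cN)$ is a monomial $m_{k+1}$. It is locally generated by one entry of a matrix of generators of $\cN$. Use this entry as a pivot for row and column operations.
\end{proof}

So $\cM$ is monomial exactly when it has the form \eqref{eq:smith}.

\subsection{Truncation}
The next lemma compares $\cM$ with $\cM+\ka\Om$.

\begin{lemma}\label{lem:compare}
Let $\ka$ be a function. Suppose that $\cM$ is generated by forms $\theta_1,\ldots,\theta_k$ and a submodule $\cN$, and that $\zeta_1,\ldots,\zeta_k\in\cD$ satisfy $\theta_i(\zeta_j)=\ka\,\delta_{ij}$ and $\cN(\zeta_j)=0$. Then:
\begin{enumerate}
\item $I_j(\cM+\ka\Om)=I_j(\cM)$ for $j\le k$;
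\item $I_{k+1}(\cM+\ka\Om)=I_{k+1}(\cM)+\ka I_k(\cM)$;
\item if $\xi\in\cD$ annihilates all $\theta_i$ and $\cN(\xi)\subset(\ka)$, then $\cN(\xi)I_k(\cM)\subset I_{k+1}(\cM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta$ be a product of $j$ forms, each a $\theta_i$ or a section of $\cN$. If some $\theta_i$ is not a factor, then
\begin{equation}\label{eq:contract}
\iota_{\zeta_i}(\theta_i\wedge\Theta)=\ka\,\Theta ,
\end{equation}
so the coefficients of $\ka\Theta$ lie in $I_{j+1}(\cM)$. Hence $\ka I_j(\cM)\subset I_{j+1}(\cM)$ for $j<k$. Since $I_j(\cM+\ka\Om)=\sum_l\ka^lI_{j-l}(\cM)$ for $j\le n$, this gives (1), and (2) when $k<n$ (the only case in which (2) is meant).

For (3), take $j=k$. By \eqref{eq:contract}, only $\Theta=\theta_1\wedge\cdots\wedge\theta_k$ remains to be considered. For this form, $\iota_\xi(\eta\wedge\Theta)=\eta(\xi)\Theta$ for all $\eta\in\cN$.
\end{proof}

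\section{Invariants of a Frobenius system}\label{sec:inv}
Condition \eqref{eq:frob} can be checked on generators. It holds for $\Om$, and it is preserved by pull-back, by sums and by multiplication by a monomial.

\subsection{The class}
\begin{definition}
A \emph{symmetry} of $\cM$ is a local section $\xi$ of $\cD$ whose Lie derivative satisfies $L_\xi\cM\subset\cM$. The \emph{class} $\cl_a\cM$ is the codimension, in the fibre $\cD(a)=\cD_a/\fm_a\cD_a$, of the span of the values of all symmetries defined near $a$.
\end{definition}

Thus $0\le\cl_a\cM\le n$. Every logarithmic field is a symmetry of $\ka\Om$, for any monomial $\ka$. The following lemma is the only place where we use \eqref{eq:frob}.

\begin{lemma}\label{lem:cartan}
Let $\cM$ be a Frobenius system and $\ka$ a monomial. Every $\xi\in\cD$ with $\cM(\xi)\subset(\ka)$ is a symmetry of $\cM+\ka\Om$.
\end{lemma}

\begin{proof}
Let $\om\in\cM$, and write $d\om=\sum\eta_i\wedge\theta_i$ with $\eta_i\in\Om$, $\theta_i\in\cM$. Then
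$$
L_\xi\om=d(\om(\xi))+\sum\eta_i(\xi)\theta_i-\sum\theta_i(\xi)\eta_i\ \in\ \cM+\ka\Om .\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:class}
Let $\pi:X'\to X$ be an admissible sequence to which all symmetries of $\cM$ lift. Let $\ka$ be a monomial on $X'$, or zero, and let $\pi(b)=a$.
\begin{enumerate}
\item $\cl_b(\cM'+\ka\Om')\le\cl_a\cM$.
\item Let $\cT\subset\fm_a$ be an ideal that becomes a monomial at $b$. Suppose that $\p z$ is a unit, for some $z\in\cT$ and $\p\in\cD_a$, and that the fields in $\cT\p$ lift to symmetries of $\cM'+\ka\Om'$. Then the inequality is strict.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $n-\cl_a\cM$ symmetries with independent values at $a$. Their lifts are symmetries of $\cM'+\ka\Om'$, and they have independent images under $\cD'(b)\to(\pi^*\cD)(b)$. This proves (1).

For (2), choose $\tau\in\cT$ generating $\cT$ at $b$. The form $dz/\tau$ belongs to $\Om'_b$, and its value on $\tau\p$ is a unit. So $\tau\p$ is nonzero in $\cD'(b)$. Its image in $(\pi^*\cD)(b)$ is zero, since $\tau(a)=0$. It is therefore independent of the preceding symmetries.
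\end{proof}

\subsection{The residual ideal and its derivatives}
Let $\cM$ be a $k$-monomial Frobenius system of generic rank $>k$. Define coherent sheaves
\begin{gather*}
\cJ:=I_{k+1}(\cM)/I_k(\cM),\qquad \cA:=\{\xi\in\cD:\ \cM(\xi)\subset\cJ\},\\
\cJ_0:=\cJ,\qquad\cJ_{j+1}:=\cJ_j+\cA(\cJ_j),\qquad\cJ_\infty:=\textstyle\bigcup_j\cJ_j .
\end{gather*}
The chain $\cJ_j$ is stationary (near any compact set). In the notation of \eqref{eq:split}, $\cJ=I_1(\cN)$, and $\cA$ contains $\xi_{k+1},\ldots,\xi_n$. Since $\cD$ preserves monomials, $\cJ_\infty\subset(m_k)$.

A symmetry $\xi$ of $\cM$ preserves each $I_j(\cM)$, by the Leibniz rule, so it preserves $\cJ$. The identity $\om([\xi,\zeta])=\xi(\om(\zeta))-(L_\xi\om)(\zeta)$ gives $[\xi,\cA]\subset\cA$. Therefore \emph{every symmetry preserves every $\cJ_j$}.

\begin{lemma}\label{lem:modify}
Let $\cT,\cK$ be coherent ideals with nonzero stalks, such that
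\begin{equation}\label{eq:hyp}
\cT\cJ\subset\cK\subset(m_k),\qquad \cT\cdot\cA(\cK)\subset\cK .
\end{equation}
Let $X_1\to X$ be the principalization of $\cK$, let $\ka$ be the resulting monomial, and put $\cM^+:=\cM_1+\ka\Om_1$ on $X_1$.
\begin{enumerate}
\item The fields in $\cT\cA$ lift to symmetries of $\cM^+$.
\item Let $X'\to X_1$ be an admissible sequence that makes $\cM^+$ $k$-monomial, and to which all symmetries of $\cM^+$ lift. Then $\cM'$ is $k$-monomial. The sheaves $\cJ',\cA'$ associated to $\cM'$ satisfy
$$
\cT\cJ\subset\cJ'\subset\cJ\cO_{X'},\qquad\cT\cA\subset\cA',
$$
and $I_{k+1}(\cM'+\ka\Om')=I_k(\cM')\cdot(\cJ'+(\ka))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use \eqref{eq:split} near a point $a\in X$. The fields in $(\cK/m_i)\xi_i$, $i\le k$, preserve $\cK$, because $\xi_i(\cK)\subset(m_k)\subset(m_i)$. The fields in $\cT\cA$ preserve $\cK$ by hypothesis. Both kinds map $\cM$ into $\cK$. By Theorem \ref{thm:princ}(3) and Lemma \ref{lem:cartan}, they lift to symmetries of $\cM^+$. This proves (1), and shows that both kinds lift to $X'$.

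Let $b\in X'$ lie over $a$, and choose the generator $\ka$ at $b$ in $\cK_a$. Lemma \ref{lem:compare} applies at $b$, with $\theta_i=m_i\om_i$ and $\zeta_i=(\ka/m_i)\xi_i$. Its first two parts show that $\cM'$ is $k$-monomial, and give the last formula. Its third part, for the fields $t\xi_i$ with $t\in\cT$ and $i>k$, gives $\cT\cJ\subset\cJ'$. Hence $\cM'(\cT\cA)\subset\cJ'$, that is, $\cT\cA\subset\cA'$.

Finally, a nonzero product of $k+1$ of our generators of $\cM$ has a factor in $\cN\subset\cJ\Om$. So $I_{k+1}(\cM')\subset\cJ\cdot I_k(\cM')$.
\end{proof}

\section{Monomialization of a Frobenius system}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:frob}}
Fix $n$. For $-1\le c\le n$ and $0\le k\le n$, consider the following assertion.

\smallskip\noindent
$P(c,k)$. \emph{Let $\cM$ be a Frobenius system of generic rank $\ge k$, and let $B$ be the set where $\cM$ is not $k$-monomial. Suppose that $\cl_a\cM\le c$ for all $a\in B$. Then one can associate to $\cM$, compatibly with \'etale morphisms, an admissible sequence with centres over $B$ that makes $\cM$ $k$-monomial, and to which all symmetries of $\cM$ lift.}

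\smallskip
The theorem is $P(n,r)$. The assertions $P(c,0)$ and $P(-1,k)$ are trivial, since $B=\emptyset$. It is thus enough to deduce $P(c,k+1)$ from $P(c,k)$ and $P(c-1,k+1)$.

Let $\cM$ and $B$ be as in $P(c,k+1)$. Call an admissible sequence \emph{permissible} if its centres lie over $B$ and all symmetries of $\cM$ lift to it. After a permissible sequence, the hypothesis of $P(c,k+1)$ still holds, by Lemma \ref{lem:class}(1). A composite of sequences, each permissible for the current pull-back of $\cM$, is permissible. We may therefore reset the notation after each of the following steps.

\medskip\noindent
{\bf Step 1.} Reduction to the case that $\cM$ is $k$-monomial.

\smallskip
Apply $P(c,k)$. The resulting sequence is permissible.

\medskip\noindent
{\bf Step 2.} Reduction to the case that $\cJ_\infty$ is a monomial.

\smallskip
Apply Lemma \ref{lem:modify} with $\cT=\cO$ and $\cK=\cJ_\infty$. Outside $B$, the ideal $\cK=\cJ$ is already a monomial, and $\cM^+$ is monomial by \eqref{eq:split}. Symmetries of $\cM$ preserve $\cK$, so they lift to symmetries of $\cM^+$. By Lemma \ref{lem:class}(1), $\cM^+$ has class $\le c$ over $B$.

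Let $X'\to X_1$ be given by $P(c,k)$ for $\cM^+$. Then $X'\to X$ is permissible. By Lemma \ref{lem:modify}, $\cM'$ is $k$-monomial, $\cJ'=\cJ\cO_{X'}\subset(\ka)$ and $\cA\subset\cA'$. It follows that $\cJ'_\infty$ both contains $(\ka)$ and is contained in it.

\medskip\noindent
{\bf Step 3.} Decreasing the order of the residual ideal.

\smallskip
We now have $\cJ_\rho=(\mu)$, for a monomial $\mu$ and some $\rho\ge0$. If $\rho=0$, then $\cM$ is $(k+1)$-monomial. Suppose that $\rho>0$. We construct a permissible sequence after which $\cM$ is still $k$-monomial and $\cJ_{\rho-1}$ is a monomial. Set
\begin{equation}\label{eq:K}
\cT:=\cJ_{\rho-1}/\mu,\qquad\cK:=\sum_{j=0}^{\rho-1}\cT^{j+1}\cJ_j .
\end{equation}
Then $\cT+\cA(\cT)=\cO$ and $\cT\cJ\subset\cK\subset(\mu)\subset(m_k)$. Moreover,
$$
\cT\cdot\cA(\cT^{j+1}\cJ_j)\subset\cT^{j+1}\cJ_j+\cT^{j+2}\cJ_{j+1},\qquad
\cT^{\rho+1}\cJ_\rho=\cT^{\rho}\cJ_{\rho-1}.
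$$
So \eqref{eq:hyp} holds. Let $X_1$, $\ka$, $\cM^+$ be as in Lemma \ref{lem:modify}. Since $\cT$ is a factor of $\cK$, it becomes a monomial $\tau$ on $X_1$. Symmetries of $\cM$ preserve $\cK$, so they lift to symmetries of $\cM^+$.

Outside $B$ we have $\cJ=(\mu)$, so the zero set $V(\cT)$ lies in $B$. Outside $V(\cT)$ we have $\cK=(\mu)\supset\cJ$, so $\cM^+$ is monomial there, by \eqref{eq:split}. At a point of $V(\cT)$, there are $z\in\cT$ and $\p\in\cA$ with $\p z$ a unit. By Lemmas \ref{lem:modify}(1) and \ref{lem:class}(2), $\cM^+$ has class $\le c-1$ at all points over $V(\cT)$.

We can thus apply $P(c-1,k+1)$ to $\cM^+$, obtaining $X'\to X_1$. The composite $X'\to X$ is permissible. By Lemma \ref{lem:modify}(2), $\cM'$ is $k$-monomial and
$$
\cJ'+(\ka)=(\mu')
$$
is a monomial. We claim that $\tau^{j+1}\cJ_j\subset\cJ'_j$ for all $j$. The case $j=0$ is in Lemma \ref{lem:modify}(2). If $f\in\cJ_j$ and $\xi\in\cA$, then $\tau\xi\in\cA'$. Since $\tau\xi$ is logarithmic,
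$$
(\tau\xi)(\tau^{j+1}f)\equiv\tau^{j+2}\,\xi(f)\mod(\tau^{j+1}f).
$$
The claim follows by induction. By \eqref{eq:K}, $\cJ'_{\rho-1}$ contains $\ka$, so it contains $\mu'$. It is contained in $(\mu')$ because $\cJ'$ is. Hence $\cJ'_{\rho-1}=(\mu')$, as required.

\medskip
After $\rho$ applications of Step 3, $\cM$ is $(k+1)$-monomial. All the ideals that we principalized are defined intrinsically. If $\rho$ is larger than necessary on some open set, then $\cT=\cO$ there, and Step 3 has no centres over that set. So the construction is compatible with \'etale morphisms. This proves $P(c,k+1)$, and Theorem \ref{thm:frob}. \qed

\subsection{Proof of Corollary \ref{cor}}\label{subsec:cor}
(1) The saturation of a monomial system is a subbundle. Conversely, a subbundle $\cM$ that is generically integrable satisfies \eqref{eq:frob}, because $\bigwedge^2(\Om/\cM)$ is torsion-free.

(2) In a frame adapted to $F^p$, write the connection matrix in blocks $A_{ij}$, with $A_{21}$ the second fundamental form. Flatness gives $dA_{21}=-A_{21}\wedge A_{11}-A_{22}\wedge A_{21}$. So the entries of the $A_{21}$, for all $p$, generate a Frobenius system, and its formation commutes with pull-back.

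(3) Apply Theorem \ref{thm:frob} to $\cM=\cM_1+t\cM_2$ on $X\times\IA^1$, with $(t=0)$ added to the divisor. The strict transform $S$ of $(t=0)$, with the divisor cut out by the other components, is obtained from $(X,E)$ by admissible blowings-up. Its logarithmic cotangent bundle is a subbundle of $\Om'|_S$, and contains the restrictions of the forms coming from $X$.

Let $r_1$ be the generic rank of $\cM_1$. For $j\le r_1$, the monomial $I_j(\cM')$ restricts to $I_j(\cM_1)$, computed on $S$. For $l>0$, the ideal $t^{-l}I_{r_1+l}(\cM')$ restricts to $I_{r_1}(\cM_1)$ times the ideal of minors of order $l$ of the image of $\cM_2$. So the latter is a monomial or zero, and Lemma \ref{lem:smith} applies. \qed

\section{Strong desingularization of the cotangent sheaf}\label{sec:strong}
In this section, $X_0$ is algebraic, $\s:(X,E)\to X_0$ is a resolution and $\cM=\s^*\Om^1_{X_0}$. Outside $E$ we have $\cM=\Om$. By Theorem \ref{thm:frob}, we can therefore assume that $\cM$ is monomial:
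\begin{equation}\label{eq:diag}
\cM=\bigoplus_{i=1}^n\cO\,m_i\om_i\quad\text{locally},\qquad m_1\mid\cdots\mid m_n .
\end{equation}
We use the following result.

\begin{theorem}[{\cite[Theorem 1.2]{BBGM}}]\label{thm:BBGM}
If $I_1(\cM),\ldots,I_n(\cM)$ are monomials, then there are Hsiang-Pati coordinates at every point of $X$.
\end{theorem}

In such coordinates, the forms $d(u^{\alpha_i})/u^{\alpha_i}$ and $d(u^{\beta_j}v_j)/u^{\beta_j}$ are a basis of $\Om$. So the $\alpha_i,\beta_j$, in increasing order, are the exponents of $m_1,\ldots,m_n$.

\subsection{Lipschitz ideals}
Recall that $\Om^1_X\subset\Om$ denotes the forms without poles.

\begin{definition}
An ideal $\cK$ is \emph{Lipschitz} if $d\cK\subset\cM+\cK\,\Om^1_X$.
\end{definition}

The condition can be checked on generators, and it is preserved by sums and by pull-back. It holds if $\cK$ is generated by functions $f$ with $df\in\cM$. Over $\IC$, such functions have bounded gradient for the metric of $X_0$, which explains the name.

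\begin{lemma}\label{lem:criterion}
If $m_1,\ldots,m_n$ are Lipschitz at $a$, then all Hsiang-Pati coordinates at $a$ satisfy condition (4) of Conjecture \ref{conj}.
\end{lemma}

\begin{proof}
Suppose that (4) fails for $\beta=\beta_{j_0}$. Choose $w\in\IQ^s$ orthogonal to all $\alpha_i\le\beta$, with $\langle w,\beta\rangle=1$, and put
$$
\delta=\sum_iw_iu_i\p_{u_i}-\sum_j\langle w,\beta_j\rangle v_j\p_{v_j}.
$$
Then $\delta$ annihilates all the forms \eqref{eq:HP}, except perhaps the $d(u^{\alpha_i})$ with $\alpha_i>\beta$. So $\cM(\delta)\subset\fm_au^\beta$. Also $\Om^1_X(\delta)\subset\fm_a$. Since $(u^\beta)$ is Lipschitz, $u^\beta=\delta(u^\beta)\in\fm_au^\beta$, which is absurd.
\end{proof}

The monomial $m_n$ is always Lipschitz, because $m_n\Om\subset\cM$. Theorem \ref{thm:strong} therefore follows from Theorem \ref{thm:BBGM}, Lemma \ref{lem:criterion} and the next proposition, applied for $k=n-1,\ldots,1$.

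\begin{proposition}\label{prop:level}
Let $1\le k<n$, and suppose that $m_{k+1}$ is Lipschitz. Then there is an admissible sequence with centres over $E$, after which $\cM'$ is monomial, $m_i'=m_i$ for $i>k$, and $m'_k$ is Lipschitz.
\end{proposition}

We fix $k$ for the rest of the section, and put $\la:=m_{k+1}$.

\subsection{Approximation by a variety of dimension $k-1$}
\begin{lemma}\label{lem:approx}
Let $U\subset X_0$ be an affine open set, embedded in $\IA^N$. There is a closed subvariety $\Delta\subset\IA^N$ of dimension $\le k-1$ such that, \'etale locally on $\s^{-1}(U)$, the morphism $\s$ is congruent modulo $m_k$ to a morphism $g$ with values in $\Delta$.
\end{lemma}

\begin{proof}
Take Hsiang-Pati coordinates at a point of $\s^{-1}(U)$. List the functions $u^{\alpha_i}$, $u^{\beta_j}v_j$ as $F_1,\ldots,F_n$, in increasing order of their exponents in $u$. Their exponents in $(u,v)$ form a basis of $\IQ^n$. So there are $\IQ$-linear combinations $\delta_1,\ldots,\delta_n$ of the $u_i\p_{u_i}$, $v_j\p_{v_j}$ such that $\delta_jF_j=F_j$, and $\delta_jF_i=0$ for $i\ne j$. If $j\ge k$, the components of $\delta_j\s$ lie in $\cM(\delta_j)=(F_j)\subset(m_k)$.

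Let $g$ be the sum of the terms of the Taylor series of $\s$ that are not divisible by $m_k=u^\gamma$. Then $\s-g=\prod_i(1-R_i)\s$, where
$$
R_if=\sum_{l<\gamma_i}\frac{u_i^l}{l!}\,(\p_{u_i}^lf)|_{u_i=0}.
$$
The $R_i$ preserve algebraic power series, so $g$ is defined on a connected \'etale neighbourhood. Each $\delta_j$ acts diagonally on the monomials in $(u,v)$; hence $\delta_jg=0$ for $j\ge k$. Thus $g$ has generic rank $\le k-1$, and the closure of its image has dimension $\le k-1$. Finitely many such neighbourhoods cover $\s^{-1}(U)$. Let $\Delta$ be the union of the corresponding closures.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $U\subset X_0$ be a nonempty affine open set. There are coherent ideals $\cH_0\subset\cH_1\subset\cdots$ on $X$, with $\cH_j=\cO$ for large $j$, such that:
\begin{enumerate}
\item $d\cH_j\subset\cH_{j+1}\cM+\cH_j\Om^1_X$;
\item $\cH_0\subset\sum_{l\ge1}m_k^l\cH_l$;
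\item given $a\in\s^{-1}(U)$ and a decomposition \eqref{eq:diag} at $a$, the stalk $\cH_{j+1,a}$ is generated by $\cH_{j,a}$ and by functions $f_1$ that occur in identities
$$
df=f_1\theta_1+\cdots+f_k\theta_k,\qquad f\in\cH_{j,a},\quad f_i\in\cH_{j+1,a},
$$
where $\theta_1,\ldots,\theta_k,m_{k+1}\om_{k+1},\ldots,m_n\om_n$ is a basis of $\cM_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Delta$ as in Lemma \ref{lem:approx}. Let $L$ be the space of linear maps $\ell:\IA^N\to\IA^k$. The pairs $(\ell,\ell(x))$, $x\in\Delta$, lie in a proper subvariety of $L\times\IA^k$, for reasons of dimension. Let $P(\ell,y)\ne0$ be a polynomial vanishing on them, and let $D\ge1$ be its degree in $y$. On $U$, let $\cH_j$ be generated by the functions
\begin{equation}\label{eq:gens}
(\p_y^\alpha P)(\ell,\ell(x)),\qquad|\alpha|\le j,\quad\ell\in L(\IK).
\end{equation}
Then $\cH_D=\cO_U$ and $d\cH_j\subset\cH_{j+1}\Om^1_U$. Expanding $0=P(\ell,\ell\circ g)$ by Taylor's formula about $y=\ell\circ\s$, we get (2) on $\s^{-1}(U)$.

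The functions \eqref{eq:gens} are polynomial in $\ell$, so the same ideals are generated when $\ell$ runs over any Zariski dense subset of $L(\IK)$. Given $a$, take the set of $\ell$ for which the forms $\theta_i=d(\ell_i\circ\s)$ complete the $m_i\om_i$, $i>k$, to a basis of $\cM_a$. This set is dense, because the differentials of the components of $\s$ generate $\cM_a$. The chain rule now gives (3), after reordering the $\theta_i$.

It remains to extend the ideals. Let $\fb$ be the ideal of $X_0\setminus U$, and let $\cE_j$ be any coherent ideal on $X_0$ extending $\cH_j$. Put $\cH_j=\cO_{X_0}$ for $j\ge D$, and $\cH_j=\fb^{N_j}\cE_j$ for $j=D-1,\ldots,0$, with $N_j$ chosen as follows. An inclusion of coherent subsheaves that holds over $U$ holds everywhere once the smaller one is multiplied by a power of $\fb$. Since
$$
d(\fb^{N_j}\cE_j)\subset\fb^{N_j-1}(\cE_j\Om^1_{X_0}+\cO\,d\cE_j),
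$$
we have $\cH_j\subset\cH_{j+1}$ and $d\cH_j\subset\cH_{j+1}\Om^1_{X_0}$ for large $N_j$. The pull-backs to $X$ then satisfy (1). The right side of (2) does not involve $N_0$, so (2) holds on all of $X$ for large $N_0$.
\end{proof}

Cover $X_0$ by finitely many affine open sets $U_\nu$, and let $\cH_{\nu,j}$ be the corresponding chains. We omit $\nu$ when it is fixed. To keep our centres over $E$, we pass to the ideals
$$
\cB_j:=\sum_{l\ge0}\la^l\cH_{j+l}=\cH_j+\la\cB_{j+1}.
$$
They increase with $j$, and each contains a power of $\la$. They satisfy
\begin{equation}\label{eq:B}
d\cB_j\subset\cB_{j+1}\cM+\cB_j\Om^1_X,\qquad\cB_0\subset\sum_{l\ge1}m_k^l\cB_l .
\end{equation}
The first inclusion follows by descending induction on $j$, because $\la$ is Lipschitz and $\la\cB_{j+2}\subset\cB_{j+1}$. The second holds because $m_k\mid\la$. Both persist after blowing up.

\begin{lemma}\label{lem:ratio}
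Let $e\ge1$, and let $\ka$ be a monomial on an admissible modification $X'$ of $X$. Suppose that, at some point, $\cB_e=(h)$ is principal, $\cB_{e-1}\subset\ka\cB_e$ and $\ka\cB_{e+1}\subset\cB_e$. Then $\cB_{e-1}/h$ is Lipschitz at this point.
\end{lemma}

\begin{proof}
For $f\in\cB_{e-1}$, write $d(f/h)=df/h-(f/h)\,dh/h$. By \eqref{eq:B}, the first term lies in $\cM'+(\cB_{e-1}/h)\Om^1_{X'}$. The second lies in $(f/h)(\cB_{e+1}/h)\cM'+(f/h)\Om^1_{X'}$. Finally, $(f/h)\cB_{e+1}\subset\ka\cB_{e+1}\subset(h)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:level}}
Consider an admissible sequence $\pi:X'\to X$ with centres over $E$, and a monomial $\ka$ on $X'$ such that $m_k\mid\ka\mid\la$. The symbols $m_i,\om_i,\xi_i$ will always refer to $X$. Put
$$
\cG_\ka:=\{\xi\in\pi^*\cD:\ \cM(\xi)\subset(\ka)\}
=\bigoplus_{i\le k}\cO\,(\ka/m_i)\xi_i\ \oplus\ \bigoplus_{i>k}\cO\,\xi_i .
$$
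We call $(X',\ka)$ a \emph{stage} if, at every point of $X'$:
\begin{enumerate}
\item[(a)] $\cG_\ka\subset\cD'$;
\item[(b)] the free module $\cM'$ has a basis with at least $n-k+1$ elements in $\ka\Om'$;
\item[(c)] either $\ka=m_k$ or $\ka$ is Lipschitz.
\end{enumerate}
The pair $(X,m_k)$ is a stage. A stage remains one after any admissible sequence over $E$ to which the sections of $\cG_\ka$ lift.

\medskip\noindent
{\bf Step 1.} Preparation of a stage.

\smallskip
For each $\nu$ and $j$, set
$$
\cC_{\nu,j}:=\sum_{l\ge0}\ka^l\cB_{\nu,j+l}=\cB_{\nu,j}+\ka\,\cC_{\nu,j+1}.
$$
By \eqref{eq:B}, $\cG_\ka(\cB_j)\subset\ka\cB_{j+1}+\cB_j$. So $\cG_\ka$ preserves each $\cC_{\nu,j}$. These ideals are trivial outside the divisor, and almost all equal $\cO$. By principalizing their product, we get a stage at which all $\cC_{\nu,j}$ are monomials. Call such a stage \emph{prepared}.

For $b\in X'$, let $e_\nu(b)$ be the least $e\ge0$ such that
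$$
\ka\cB_{\nu,j+1}\subset\cB_{\nu,j}\quad\text{at }b,\text{ for all }j\ge e .
$$
An equivalent condition is that $\cB_{\nu,j}=\cC_{\nu,j}$ at $b$ for all $j\ge e$. The numbers $e_\nu(b)$ are bounded. They do not increase under blowing up, or when $\ka$ is replaced by a multiple.

\medskip\noindent
{\bf Step 2.} Reduction to a prepared stage where, at every point, some $e_\nu$ is zero.

\smallskip
Suppose that, at a prepared stage, the vector $(e_\nu(b))_\nu$ has only positive entries for some $b$. Let $(e_\nu)$ be the lexicographically largest such vector, and set
$$
\cT:=\sum_\nu\cB_{\nu,e_\nu-1}/\cC_{\nu,e_\nu-1},\qquad\cK:=\ka\cT .
$$
If $b\in V(\cT)$, then $e_\nu(b)\ge e_\nu$ for all $\nu$. So $V(\cT)$ is exactly the set where the value $(e_\nu)$ is attained. Outside it, $\cK=(\ka)$.

Let $b\in V(\cT)$. At $b$, the ideal $\cB_{\nu,e_\nu}=\cC_{\nu,e_\nu}$ is a monomial $h_\nu$. The principal ideal $\cC_{\nu,e_\nu-1}=\cB_{\nu,e_\nu-1}+(\ka h_\nu)$ differs from its first summand, so it equals the second. Hence
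\begin{equation}\label{eq:newK}
\cB_{\nu,e_\nu-1}\subsetneq(\ka h_\nu),\qquad\cK=\sum_\nu\cB_{\nu,e_\nu-1}/h_\nu\qquad\text{at }b .
\end{equation}
Thus $\cK$ contains $\la$, and $\cK$ is Lipschitz at $b$ by Lemma \ref{lem:ratio}.

Let $X''\to X'$ be the principalization of $\cK$, and let $\ka'$ be the resulting monomial. Then $\ka\mid\ka'\mid\la$, and the centres lie over $V(\cT)$, hence over $E$. We check that $(X'',\ka')$ is a stage. Condition (c) has just been proved.

For (a), consider the fields in $(\cK/m_i)\xi_i$, $i\le k$, and the fields $\xi_i$, $i>k$. They belong to $\cG_\ka\subset\cD'$, and they map $\cM'$ into $\cK$, since $\la\in\cK$. At each point, $\cK$ is Lipschitz or a monomial, so these fields preserve $\cK$. They therefore lift to $X''$, where they generate $\cG_{\ka'}$.

For (b), we need only consider points over some $b\in V(\cT)$. Choose $\nu$ such that $b$ lies over $U_\nu$, and write $e=e_\nu$. At $b$, the ideal $\cB_e$ is generated by $\cB_{e-1}$ and by functions $\la^lf_1$, with $f_1$ as in Lemma \ref{lem:chain}(3) for $j=e+l-1$. Since $\cB_e$ is a monomial different from $\cB_{e-1}$, one such $\la^lf_1$ generates it. Then $(f_1)$ is a monomial at $b$, the quotients $f_i/f_1$ are regular, and $q:=f/f_1$ lies in $\cK$, by \eqref{eq:newK}. The form
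$$
\eta:=\theta_1+\sum_{i=2}^k\frac{f_i}{f_1}\,\theta_i=\frac{df}{f_1}=dq+q\,\frac{df_1}{f_1}
$$
therefore pulls back to a section of $\ka'\Om''$. So do the $m_i\om_i$, $i>k$. Together with $\theta_2,\ldots,\theta_k$, these forms are a basis of $\cM''$. This proves (b).

At every point over $V(\cT)$, the monomial $\ka'$ equals one of the summands in \eqref{eq:newK}. For that $\nu$, we have $\ka'\cB_{\nu,e_\nu}=\cB_{\nu,e_\nu-1}$, so $e_\nu$ has decreased. No entry has increased anywhere. After Step 1 is repeated, every value with only positive entries is lexicographically smaller than $(e_\nu)$. The process thus ends after finitely many repetitions.

\medskip\noindent
{\bf Step 3.} End of the proof.

\smallskip
At the stage reached in Step 2, $\ka$ is Lipschitz everywhere. Indeed, by (c), we need only consider a point where $\ka=m_k$. Choose $\nu$ with $e_\nu=0$ at this point. Then all $\cB_j=\cC_j$ are principal, and \eqref{eq:B} gives
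$$
\cB_0\subset\ka\,\cC_1=\ka\cB_1\subset\cB_0 .
$$
So $(\ka)=\cB_0/\cB_1$, which is Lipschitz by Lemma \ref{lem:ratio}.

Now apply Theorem \ref{thm:frob} to $\cM'+\ka\Om'$. The centres lie over $E$. The sections of $\cG_\ka$ are symmetries, by Lemma \ref{lem:cartan}, so they lift. We obtain a stage, again denoted $(X',\ka)$, at which $\ka$ is Lipschitz and $\cM'+\ka\Om'$ is monomial.

By (a), $\Om'=\Om_0\oplus\bigoplus_{i>k}\cO\,\om_i$, where $\Om_0$ is the annihilator of $\xi_{k+1},\ldots,\xi_n$. Accordingly,
$$
\cM'=\cM_0\oplus\bigoplus_{i>k}\cO\,m_i\om_i,\qquad\cM_0:=\bigoplus_{i\le k}\cO\,m_i\om_i\subset\Om_0 .
$$
Put $\zeta_i=(\ka/m_i)\xi_i\in\cD'$. For $\eta\in\Om_0$, we have $\ka\eta=\sum_{i\le k}\eta(\zeta_i)m_i\om_i$. Thus $\ka\Om_0\subset\cM_0$. Since $\cM_0+\ka\Om'=\cM'+\ka\Om'$, Lemma \ref{lem:compare}(1) shows that $\cM_0$ is $k$-monomial. So $\cM_0$ is diagonal in a basis of $\Om_0$, with monomial entries $m_1'\mid\cdots\mid m_k'\mid\ka$.

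It follows that $\cM'$ is monomial, with diagonal entries $m_1',\ldots,m_k',m_{k+1},\ldots,m_n$. By (b), $I_k(\cM')\subset\ka I_{k-1}(\cM')$; that is, $\ka\mid m_k'$. Hence $m_k'=\ka$ is Lipschitz. This proves Proposition \ref{prop:level}, and completes the proof of Theorem \ref{thm:strong}. \qed

\section{Obstructions to monomialization}\label{sec:limits}
We work over $\IC$. Neither generic integrability nor full rank can replace \eqref{eq:frob} in Theorem \ref{thm:frob}. Part (1) below is the classical obstruction given by Euler's equation; cf.\ \cite[\S1.3]{ABTW}.

\begin{proposition}
Let $\om=(y-x)\,dx/x-x\,dy$. In each of the following cases, no admissible sequence makes $I_1(\cM)$ a monomial:
\begin{enumerate}
\item $X=\IC^2$, $E=(x=0)$ and $\cM=\cO\om$;
\item $X=\IC^3$, $E=(xz=0)$ and $\cM=\cO\om+z\Om$, so that $\cM=\Om$ outside $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
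(1) On a surface, the property that $I_1(\cO\om)$ is a monomial survives the blowing-up of a point of the divisor. At a crossing point this is clear, since $\Om$ pulls back to $\Om'$. At another point, consider a nonvanishing form $f\,du/u+g\,dv$. If $f$ is a unit, the pull-back does not vanish. Otherwise $g$ is a unit, and in both charts the pull-back is an equation of the exceptional curve times a nonvanishing form.

The formal curve $y=\sum_{j\ge1}(j-1)!\,x^j$ is divergent, so it lies in no component of any divisor. Suppose that $I_1$ is a monomial on some model. Blow up further, at the points through which this curve passes. We eventually reach the origin of a chart $(x,w)$, where $y=\sum_{j=1}^N(j-1)!\,x^j+x^Nw$ and the divisor is $(x=0)$. There
$$
\om=x^N\Bigl((w-Nxw-N!\,x)\frac{dx}{x}-x\,dw\Bigr).
$$
So $I_1=x^N\cdot(x,w)$ is not principal, a contradiction.

(2) Let $S$ be the strict transform of $(z=0)$. As in \S\ref{subsec:cor}, $I_1(\cM')$ restricts to $I_1(\cO\om)$, computed on $S$. So (2) follows from (1).
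\end{proof}

Corollary \ref{cor}(3) monomializes a second system modulo the first. The two systems themselves cannot always be monomialized together while preserving the set where both are monomial.

\begin{proposition}
On $\IC^4$, with coordinates $(u,t,x,y)$ and $E=(u=0)$, let
$$
\cM_1=\langle du,\ dy,\ d(ux+ty)\rangle,\qquad\cM_2=\langle du,\ dx,\ d(uy+tx)\rangle .
$$
Both are subbundles outside $E$. No algebraic admissible sequence with centres over $E$ makes both of them monomial.
\end{proposition}

\begin{proof}
The kernels are generically spanned by $\xi_1=\p_t-(y/u)\p_x$ and $\xi_2=\p_t-(x/u)\p_y$. Suppose that both systems are monomial on $X'$. Let $R=\IC(t)[u]_{(u)}$. The morphism $\operatorname{Spec}R\to X$ given by $x=y=0$ lifts to $X'$. Let $b\in X'$ be the image of the closed point.

The kernel of $\cM_i'$ is a line subbundle of $\cD'$. It has a generator $f_i\xi_i$ at $b$, where $f_i=(f_i\xi_i)(t)\in\cO_b$. The logarithmic derivation $\p_t$ of $R$ defines an element of $\cD'\otimes R$, which equals $\xi_i$ over the fraction field. So $f_i\p_t$ is part of a basis of $\cD'\otimes R$. It follows that $f_i$ is a unit in $R$, and hence in $\cO_b$.

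Therefore $\xi_1-\xi_2=(x\p_y-y\p_x)/u$ is a derivation of $\cO_b$. Applying it $2N$ times to $x$, we get $x/u^{2N}\in\cO_b$ for all $N$. Since $u\in\fm_b$, this contradicts Krull's intersection theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABTW}
D. Abramovich, A. Belotto da Silva, M. Temkin and J. W{\l}odarczyk,
\textit{Principalization on logarithmically foliated orbifolds}, preprint (2025), arXiv:2503.00926.

\bibitem{ATW}
D. Abramovich, M. Temkin and J. W{\l}odarczyk,
\textit{Principalization of ideals on toroidal orbifolds},
J. Eur. Math. Soc. \textbf{22} (2020), 3805--3866.

\bibitem{Be}
A. Belotto da Silva,
\textit{Global resolution of singularities subordinated to a $1$-dimensional foliation},
J. Algebra \textbf{447} (2016), 397--423.

\bibitem{BB}
A. Belotto da Silva and E. Bierstone,
\textit{Monomialization of a quasianalytic morphism},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{56} (2023).

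\bibitem{BBGM}
A. Belotto da Silva, E. Bierstone, V. Grandjean and P.D. Milman,
\textit{Resolution of singularities of the cotangent sheaf of a singular variety},
Adv. Math. \textbf{307} (2017), 780--832; numbering as in arXiv:1504.07280.

\bibitem{BM1}
E. Bierstone and P.D. Milman,
\textit{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant},
Invent. Math. \textbf{128} (1997), 207--302.

\bibitem{BM2}
E. Bierstone and P.D. Milman,
\textit{Functoriality in resolution of singularities},
Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 609--639.

\bibitem{EDS}
R.L. Bryant, S.S. Chern, R.B. Gardner, H.L. Goldschmidt and P.A. Griffiths,
Exterior differential systems, Springer, New York, 1991.

\bibitem{HP}
W.C. Hsiang and V. Pati,
\textit{$L^2$-cohomology of normal algebraic surfaces. I},
Invent. Math. \textbf{81} (1985), 395--412.

\bibitem{J}
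Y. Jiang,
\textit{Local resolution of the second log-Fitting ideal}, preprint (2026), arXiv:2611.04723.

\bibitem{K2}
J. Koll\'ar,
\textit{Effective Nullstellensatz for arbitrary ideals},
J. Eur. Math. Soc. \textbf{1} (1999), 313--337.

\bibitem{K}
J. Koll\'ar,
Lectures on resolution of singularities,
Ann. of Math. Stud. \textbf{166}, Princeton Univ. Press, 2007.

\bibitem{M}
T. Mostowski,
\textit{Lipschitz equisingularity},
Dissertationes Math. \textbf{243} (1985).

\bibitem{PS}
W. Pardon and M. Stern,
\textit{Pure Hodge structure on the $L_2$-cohomology of varieties with isolated singularities},
J. Reine Angew. Math. \textbf{533} (2001), 55--80.

\bibitem{W}
J. W{\l}odarczyk,
\textit{Simple Hironaka resolution in characteristic zero},
J. Amer. Math. Soc. \textbf{18} (2005), 779--822.

\bibitem{W2}
J. W{\l}odarczyk,
\textit{Resolution of singularities of analytic spaces},
Proceedings of G\"okova Geometry-Topology Conference 2008, G\"okova, 2009, 31--63.

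\bibitem{Y}
B. Youssin,
\textit{Monomial resolutions of singularities},
abstract, Conference on Geometric Analysis and Singular Spaces, Oberwolfach, 1998 (cited after \cite{BBGM}).

\end{thebibliography}

\end{document}
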